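\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb,enumitem}
\usepackage[margin=27mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\setlist[enumerate]{label=\textup{(\roman*)}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\hh}{\mathfrak h}
\newcommand{\ddb}{\partial\bar\partial}
\DeclareMathOperator{\tr}{tr}
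\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Nm}{Nm}
\title[Runge approximation in orbifolds]{Runge Approximation in\\ Calabi--Yau and Fano Orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove Runge's theorem, with jet interpolation, for holomorphic curves in projective klt orbifolds whose canonical class is numerically trivial or anti-ample. The approximating curves acquire no new intersection with a prescribed subvariety of codimension two. Consequently, every projective manifold of numerical Kodaira dimension zero is Oka-1, and so is the smooth locus of every klt Calabi--Yau or Fano variety. In particular, Campana's conjecture on dense entire curves holds for both classes of orbifolds from which special manifolds are built. The proof combines extremal bordered curves for a singular Ricci-flat metric with a quantitative Sard theorem.
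\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Campana~\cite{Cam04} conjectured that a special projective manifold contains a dense entire curve. Oka theory suggests a stronger conclusion: such a manifold should receive holomorphic maps from open Riemann surfaces as freely as $\C$ does. Alarc\'on and Forstneri\v{c}~\cite{AF25} made this precise.

\begin{definition}
A connected complex manifold $V$ is \emph{Oka-1} if the following holds. Let $M$ be an open Riemann surface and $f:M\to V$ a continuous map, holomorphic near a compact Runge set $K$ and a closed discrete set $\Sigma$. Then $f$ is homotopic to holomorphic maps that approximate it uniformly on $K$ and agree with it to prescribed finite orders on $\Sigma$.
\end{definition}

An Oka-1 manifold has a dense entire curve through any countable subset, and its Kobayashi pseudometric vanishes. An, Du, Guo, Wang, and Xie conjecture that every special projective manifold is Oka-1~\cite[Conjecture~10.1]{ADGWXa}. They prove that rationally connected projective manifolds are Oka; the Oka-1 property for these is due to Du, Guo, and Xie~\cite{DGXb}. In Kodaira dimension zero, the Oka property is known for tori, K3 surfaces~\cite{OAIa}, and particular Calabi--Yau and hyperk\"ahler manifolds~\cite{XZ26,ADGWXb}. The Kobayashi pseudometric is known to vanish on many hyperk\"ahler manifolds~\cite{KLV14}. Here we prove the conjecture for the whole class.

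\begin{theorem}\label{thm:kappa}
Every projective manifold of numerical Kodaira dimension zero is Oka-1.
\end{theorem}

Minimal models of these manifolds are singular in general, and the proof takes place in their smooth loci.

\begin{theorem}\label{thm:klt}
Let $V$ be a projective klt variety with $K_V\equiv0$ or with $-K_V$ ample. Then $V_{\rm reg}$ is Oka-1, and so is every projective manifold birational to $V$.
\end{theorem}

A \emph{Calabi--Yau}, respectively \emph{Fano}, \emph{orbifold} is a projective klt pair $(V,\Delta)$, with $\Delta=\sum(1-1/m_i)D_i$ and integers $m_i\ge2$, for which $-(K_V+\Delta)$ is numerically trivial, respectively ample. The minimal model program predicts that every special manifold is birationally a tower of fibrations with such fibers~\cite{Cam11}. Both theorems follow from the next one.

\begin{theorem}\label{thm:orb}
Let $(V,\Delta)$ be a Calabi--Yau or Fano orbifold and $Z_V\supset V_{\rm sing}$ a subvariety of codimension at least two. Let $K$ be a compact Runge set in an open Riemann surface $M$. Let $f$ be a holomorphic map from a neighborhood of $K$ to $V$, no component of which is mapped into $Z_V\cup\Supp\Delta$. Then $f$ can be approximated uniformly on $K$, with jet interpolation on any finite subset of $K$, by holomorphic maps $g:M\to V$ such that, on $M\setminus K$,
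\[
 g\text{ avoids }Z_V\qquad\text{and}\qquad g^*D_i\text{ is divisible by }m_i\text{ for every }i.
\]
\end{theorem}

\subsection*{Geometric applications}
Campana and Winkelmann~\cite{CW23} constructed dense entire curves in rationally connected manifolds and discussed the orbifold problem.

\begin{corollary}\label{cor:dense}
Every Calabi--Yau or Fano orbifold admits a holomorphic map $g:\C\to V_{\rm reg}$ with dense image such that each $g^*D_i$ is divisible by $m_i$.
\end{corollary}

The orbifold statement also reaches manifolds of positive Kodaira dimension. For a fibration $\pi:V'\to V$ and a prime divisor $D\subset V$, let $m(D)$ be the least multiplicity of a component of $\pi^*D$ dominating $D$. The \emph{orbifold base} is $(V,\sum(1-1/m(D))D)$.

\begin{corollary}\label{cor:fib}
A projective manifold is Oka-1 if its anticanonical bundle is nef, or if it has a fibration whose general fiber is an abelian variety and whose orbifold base is Calabi--Yau or Fano.
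\end{corollary}

We do not prove the conjecture for all special manifolds. Section~\ref{sec:end} describes the missing step.

\subsection*{Relation to earlier work}
Du, Guo, and Xie~\cite{DGXa} deform holomorphic discs along frames that are unitary on the boundary. OpenAI~\cite{OAIb} computes the second variation of extremal discs in such frames; see also~\cite{Iwa26,LSWZ26}. We borrow this device. Making the radius a variable is modeled on Struwe's monotonicity argument~\cite{Str88}. Lemma~\ref{lem:pade} follows the idea of the Nuttall--Pommerenke theorem on Pad\'e approximants~\cite{Pom73}. Lemma~\ref{lem:sard} is a Sard theorem of Yomdin's type~\cite{YC04}; related estimates with explicit dependence on the dimension appear in~\cite{LRT24}. Proposition~\ref{prop:free} is a quantitative analogue of the freeness of rational curves through very general points. The main new ingredients are that proposition, the two potentials of Section~\ref{sec:pot}, and the estimate for the radial derivative in Section~\ref{sec:ext}.

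\subsection*{How to read the proof}
The task is to enlarge the domain of a curve by an amount independent of the curve. Section~\ref{sec:jets} shows that it suffices to find, on the larger domain, a curve of area at most $k^2$ whose first $Ck^2$ Taylor coefficients are nearly right. Section~\ref{sec:free} shows that, for a suitable jet of order $2k$, a multiplier of degree $O(k)$ makes any deformation of such a curve almost invisible to these coefficients. Sections~\ref{sec:pot} and~\ref{sec:ext} minimize a weighted area and show that the minimum grows at rate $O(k^2)$ with the logarithm of the radius. Section~\ref{sec:global} deduces the theorems.

\section{Jets and approximate solutions}\label{sec:jets}

\subsection{The target and the source}
Until Section~\ref{sec:global}, $Y$ is a projective variety of dimension $n\ge2$ with canonical singularities and $K_Y\sim0$, no quasi-\'etale cover of which has positive irregularity. A finite group $\Gamma$ acts on $Y$.

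Let $X\to Y$ be a resolution obtained by blowing up an invariant ideal $\mathcal I$ cosupported on $Y_{\rm sing}$. Embed $Y$ equivariantly by a high power of an ample bundle pulled back from $Y/\Gamma$. After replacing $\mathcal I$ by a power, we may choose homogeneous coordinates $(x,\check x)$ as follows. The entries of $x=(x_0,\dots,x_m)$ are sections of $\mathcal I(1)$ and embed $X$ equivariantly in $\PP^m$. Stabilizers act trivially on the fibers of $\OO_X(1)$. The coordinates $x_0,x_1$ are general invariant sections of $\mathcal I^2(1)$.

Then $Z=\{x_0=x_1=0\}\subset X$ is the preimage of a subvariety of $Y$ of codimension two containing $Y_{\rm sing}$. Put $X^\circ=X\setminus Z$. The affine cones $\hat X$ and $\hat Y$ agree over $X^\circ$, so $x_0^e\check x$ is a polynomial in $x$ for some $e$. Let $P$ be a tuple of homogeneous generators of the ideal of $\hat X$. Write $\omega_X,\omega_Y$ for the Fubini--Study forms. The generator $\Omega$ of $K_Y$ is holomorphic on $X$ and has no zeros on $X^\circ$.

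Let $S$ be a smooth connected affine curve with a $\Gamma$-action and $z:S\to\C$ a finite invariant morphism. Assume that $\Gamma$ acts freely off $z^{-1}(0)$ and that all critical values of $z$ have modulus less than some $r_0<1$. Put $S_r=\{|z|<r\}$. A holomorphic map $g:S_r\to X$ is \emph{admissible} if it is equivariant, $x_0\circ g\not\equiv0$, and $g$ avoids $Z$ off $z^{-1}(0)$.

\begin{proposition}\label{prop:step}
There is $\sigma>0$ with the following property. Every map $f$ that is admissible near $\overline S_{e^{-\sigma}}$ can be approximated uniformly on $S_{r_0}$, with any order of contact along $z^{-1}(0)$, by admissible maps on $S_{e^{\sigma/2}}$.
\end{proposition}

The proof occupies Sections~\ref{sec:jets}--\ref{sec:ext}. Put $r_j=1-2^{-j}(1-r_0)$, and take $\sigma$ so small that $e^{-2\sigma}r_{14}>r_{13}$. Fix $f$ and let the integer $k$ tend to infinity. Constants $c,C$ are independent of $f$, $k$, and $\sigma$, whereas $c_f,C_f$ may depend on $f$.

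Write $\C[S]=\C[z]\otimes\mathsf V$ with $\mathsf V$ finite-dimensional and invariant. A germ along $z^{-1}(0)$ has an expansion $u=\sum u_jz^j$ with $u_j\in\mathsf V$. Put $[u]_N=\sum_{j<N}u_jz^j$ and $\|u\|_r^2=\sum|u_j|^2r^{2j}$. On $N$-jets this norm is submultiplicative and dominates the supremum on $S_r$, up to a factor $C\sqrt N$.

\begin{lemma}\label{lem:cartan}
Fix $r_0\le r<r'\le1$. Let $u$ be a holomorphic vector function on $S_{r'}$ with $|u|\le1$ and $\sup_{S_r}|u|\ge e^{-T}$, where $T\ge1$.
\begin{enumerate}
\item On any fixed smaller domain, $\|\log|u|\|_{L^2}\le CT$.
\item Any fixed range of radii in $(r_0,r')$ contains an annulus of width $e^{-CT}$ over which $|u|\ge e^{-CT}$.
\item If $u$ is scalar, there is a monic $D\in\C[z]$ of degree at most $CT$, with zeros in $\{|z|<r'\}$, such that $|D/u|\le e^{CT}$ on $S_r$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first assertion is the compactness of normalized subharmonic functions on a connected surface. For the others, take a largest component of $u$ and let $\Nm u$ be its product over the fibers of $z$. The quotient $(\Nm u)/u$ is holomorphic and bounded by $1$. Apply the estimates of Jensen, Harnack, and Cauchy to $\Nm u$ in the disc.
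\end{proof}

\begin{lemma}\label{lem:retract}
Put $\mathsf m(a,x)=2+|a|+|x|+|a\cdot x|^{-1}$. There are an integer $q$ and an equivariant holomorphic map
\[
 \cR(a,x)=x+\Theta(a,x)P(x)\in\hat X,\qquad |\Theta|+|d\Theta|\le\mathsf m^q,
\]
defined where $|P(x)|<\mathsf m^{-q}$.
\end{lemma}
\begin{proof}
The affine variety $\{(a,x):x\in\hat X,\ a\cdot x\ne0\}$ is smooth over the space of $a$. Formal smoothness gives a regular map $\mathcal N=x+\Theta_0P$ on $\{a\cdot x\neq0\}$ with $P\circ\mathcal N\in(P)^2$. Averaging makes it equivariant. For large $q$ its iterates converge quadratically on the stated domain. Telescoping and Cauchy's inequalities give the bounds.
\end{proof}

\subsection{From Taylor coefficients to approximation}
Choose an equivariant zero-free lift $F$ of $f$ to $\hat X$, and an equivariant $a\in\C[S]^{m+1}$ with $a\cdot F\ne0$ on $\overline S_{e^{-\sigma}}$. For a lift $G$ of a map $g$, put $h=a\cdot G$ and $x_g=G/h$. Choose generically independent equivariant holomorphic fields $E_1,\dots,E_n$ along $x_f$, tangent to $\hat X\cap\{a\cdot x=1\}$. Let $p=(p_1,\dots,p_n)$ be a tuple of polynomials in $z$ of degree less than $k$, with coefficients in the closed unit disc. With $N=C_1k^2$, we consider the conditions
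\begin{gather}
 x_g\equiv x_f+z^k\textstyle\sum p_iE_i\pmod{z^{2k}},\label{hard}\\
 \|[x_g-x_f]_N\|_{r_2}\le k^{-2}.\label{soft}
\end{gather}
The map $f_p=[\cR(a,x_f+z^k\sum p_iE_i)]$ is exponentially close to $f$ near $\overline S_{e^{-\sigma}}$. It is admissible and satisfies both conditions.

\begin{lemma}\label{lem:pade}
There are $C_0,C_1$ such that the following holds for large $k$. Let $g$ be admissible on $S_R$, where $r_{13}\le R\le2$. Suppose that $g$ has $\omega_Y$-area at most $k^2$ and satisfies \eqref{hard} and \eqref{soft}.
\begin{enumerate}
\item There is an equivariant zero-free lift $G$ to $\hat X$ with $|G|\le1$ such that $\sup_{S_{r_1}}|h|$ and $\sup_{S_{r_1}}|G_0|$ are at least $e^{-C_0k^2}$. Also $\|\log(|(x,\check x)|/|x|)\circ g\|_{L^2(S_{r_{12}})}\le Ck^2$.
\item There is an admissible $\hat g$ on $S_R$, with $\hat g\equiv f\pmod{z^k}$, whose distance from $f$ on $S_{r_0}$ is at most $C_f/k$.
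\end{enumerate}
\end{lemma}
\begin{proof}
(i) Take an equivariant zero-free lift $(x,\check x)$ of $g$ to $\hat Y$. The logarithm of its norm is a harmonic function plus a Green potential of mass $O(k^2)$. Modulo a bounded correction of periods, an invariant unit removes the harmonic part. We may therefore assume that $|(x,\check x)|\le1$ and $\sup_{S_{r_0}}|(x,\check x)|\ge e^{-Ck^2}$.

Put $v=[x_g]_N$, which is bounded by $C_f$ on $S_{r_2}$. Modulo $z^N$ we have $v_0x\equiv x_0v$, and $v_0^{e+1}\check x$ is congruent to $x_0$ times a polynomial in $v$. Schwarz's lemma gives
\[
 |v_0|^{e+1}|(x,\check x)|\le C_f|x_0|+C_f(|z|/r_2)^N.
\]
By Lemma~\ref{lem:cartan}(ii) and \eqref{soft}, some point of $S_{r_1}$ has $|(x,\check x)|\ge e^{-Ck^2}$ and $|v_0|\ge c_f$. If $C_1$ is large, then $|x_0|\ge e^{-Ck^2}$ there. This gives the $L^2$ bound. The common zeros of $x$ lie over $z=0$ and are determined by $f$; dividing them out gives $G$. Finally,
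\begin{equation}\label{pade}
 |G-hv|\le C_f(|z|/r_2)^N,
\end{equation}
which gives the lower bound for $h$.

(ii) Fix a large exponent $q_1$. Choose an annulus between $r_0$ and $r_1$, of width $e^{-Ck^2}$, over which $|hG_0|\ge e^{-Ck^2}$. By \eqref{pade}, Laurent expansion in $z$ gives there
\[
 \frac{x_g-v}{z^k(hG_0)^{q_1}}=\phi_+-\phi_-,\qquad
 |\phi_\pm|\le e^{Ck^2}(r_1/r_2)^N\le e^{-k^2},
\]
after enlarging $C_1$. Here $\phi_+$ is holomorphic inside the annulus and $\phi_-$ outside. Define a meromorphic map
\[
 x^*=v+z^k(hG_0)^{q_1}\phi_+\ \text{ inside},\qquad
 x^*=x_g+z^k(hG_0)^{q_1}\phi_-\ \text{ outside}.
\]
Since $P(v)\equiv0\pmod{z^N}$, the map $\cR(a,x^*)$ is defined off the poles. Put $\hat g=[\cR(a,x^*)]$.

Inside, $\hat g$ is $C_f/k$-close to $f$ and has the same $k$-jet. By Rouch\'e's theorem it avoids $Z$ off $z^{-1}(0)$. Outside, $h\cR(a,x^*)-G=O(e^{-k^2/2}|hG_0|)$. Thus the zeroth coordinate of this lift vanishes only where $G_0$ does, and there the lift equals $G$. Hence $\hat g$ is admissible.
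\end{proof}

\section{Freeness for a generic jet}\label{sec:free}

Curves of area $k^2$ are described by $O(k^2)$ variables and equations of bounded degree. Sard's theorem then forces their jets to move freely, with a loss that is exponential in $k$ rather than in $k^2$.

\begin{lemma}\label{lem:sard}
Let $\mathcal Z\subset\R^{N}$ be the zero set of a map $\Phi$ with at most $N$ polynomial components of degree at most $D$. Suppose that certain \emph{marked} coordinates are bounded by $1$ on $\mathcal Z$. Suppose that they include the first $\mu$ coordinates $p$, and that $p(\mathcal Z)\subset\R^\mu$ has measure at least $1/2$. Then at some point of $\mathcal Z$ there is a linear map $T:\R^\mu\to\ker d\Phi$, with $dp\circ T=\mathrm{id}$, whose marked components have Jacobian at most $C_D^{N}$.
\end{lemma}
\begin{proof}
Write $x=(p,x')$. Choose $b$ so that $\mathcal B=p(\mathcal Z\cap\{|x|\le b\})$ has measure at least $1/3$. For $\epsilon>0$, choose a regular value $e$, with $|e|\le1$, of the map $x\mapsto x'+\nabla_{x'}|\Phi|^2/(2\epsilon^2)$. Its level set $\Sigma$ is a smooth $\mu$-fold.

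For $p\in\mathcal B$, a minimizer of $|\Phi|^2/\epsilon^2+|x'-e|^2$ lies on $\Sigma$. It satisfies $|x'|\le b+2$ and $|\Phi|\le(b+1)\epsilon$. Let $\Sigma_0$ be the part of $\Sigma$ over the unit cube where these bounds hold. Consider the marked coordinates together with the components of $x'/(b+2)$ and $\Phi/((b+1)\epsilon)$. For small $\epsilon$, these at most $3N$ functions are bounded by $2$ on $\Sigma_0$.

By B\'ezout's theorem, any $\mu$ of them take almost every value at most $(2D)^N$ times on $\Sigma$. By the area formula, the sum of all their $\mu\times\mu$ minors has integral at most $C_D^N$ over $\Sigma_0$. On the other hand, $\int_{\Sigma_0}|dp|\ge1/3$. Hence $\Sigma$ is a graph over $p$ near some point of $\Sigma_0$ where this sum is at most $3C_D^N$.

Let $T_\epsilon$ be the differential of the graph. Since $p$ is one of the listed groups of functions, all singular values of their differential on the graph are at least $1$. Thus $T_\epsilon$ is bounded and $d\Phi\circ T_\epsilon=O(\epsilon)$. Let $\epsilon\to0$ along a subsequence.
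\end{proof}

Put $\cS=\{r_4<|z|<r_{12}\}$. For a section $\xi$ of $g^*TX$, write $\dot x(\xi)$ for the induced variation of $x_g$.

\begin{proposition}\label{prop:free}
There is an integer $M$, independent of $f$, such that for every large $k$ some $p$ has the following property. Let $g$ be as in Lemma~\ref{lem:pade}, and let $\xi$ be a holomorphic section of $g^*TX$ with $\int_\cS|\xi|^2_{\omega_X}\le1$. Then some monic $D\in\C[z]$ of degree $Mk$ satisfies $\|[D\dot x(\xi)]_N\|_{r_2}<1$.
\end{proposition}
\begin{proof}
Suppose that every $p$ admits a counterexample $(g,\xi)$.

\smallskip\noindent\emph{Step 1: almost solutions.}
We represent a tangent vector of $X$ by a bivector $\Xi=G\wedge U$. Then $|\xi|=|\Xi|/|G|^2$ and $\dot x=\iota_a\Xi/h^2$. The pairs representing tangent vectors are the zeros, with $G\neq0$, of
\[
 \mathbf P(G,\Xi)=\bigl(P(G),\ \iota_{dP(G)}\Xi,\ G\wedge\Xi\bigr).
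\]
Suppose that $G$ is zero-free, that $G$ and $\Xi$ are $O(e^{Ck})$, and that
\[
 \mathbf P(G,\Xi)=O(e^{Ck-k^2}|z|^N|h|^{q_1}),
\]
where $q_1$ is large and depends only on $X$. Put $\hat G=\cR(a,G)$ and $\hat\Xi=\hat G\wedge d_x\cR(\iota_a\Xi/h)$. By Lemma~\ref{lem:retract}, this pair differs from $(G,\Xi)$ by $O(e^{-k^2/2}|z|^N|h|^2)$. It therefore extends across the zeros of $h$ and defines a genuine curve with a holomorphic tangent field. The $N$-jets of $G/h$ and $\iota_a\Xi/h^2$ are unchanged.

\smallskip\noindent\emph{Step 2: an algebraic model.}
Fix $J=C_2k^2$, with $C_2$ chosen in Step~3, and $\zeta$ with $r_5<|\zeta|<r_6$. The points of $S$ over $\zeta e^{2\pi ij/J}$ are called \emph{samples}. We consider $p$, tuples $G,\Xi,u,c,b$ in $\C[S]$ of degree at most $CN$, $N$-jets $v,w,\varsigma$, and one matrix $Q$ at each sample. They are subject to the following conditions:
\begin{gather*}
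 (1+u)\mathbf P(G,\Xi)=e^{-k^2}z^Nh^{q_1}c,\qquad b\cdot G=1+u,\\
 G\equiv hv,\quad \iota_a\Xi\equiv h^2w\pmod{z^N},\qquad
 v\equiv x_f+z^k\textstyle\sum p_iE_i\pmod{z^{2k}},\\
 \|G\|_{r_8},\|\Xi\|_{r_8},\|c\|_{r_8},\|v\|_{r_2}\le k,\qquad
 \|u\|_{r_8}\le k^{-2},\qquad \|G\|_{r_2}\ge e^{-2C_0k^2},\\
 |G|^2Q=GG^*\quad\text{and}\quad|\Xi|\le k^2|G|^2\quad\text{at the samples},\\
 \|\varsigma\|_{r_2}\le1,\qquad
 \langle[z^jw]_N,\varsigma\rangle_{r_2}=\delta_{j,Mk}\quad(0\le j\le Mk).
\end{gather*}
We also keep the bound on $p$. With slack variables, this is a real algebraic set $\mathcal Z_\zeta$ with $O(N)$ variables and equations of bounded degree. For large $k$ these bounds are independent of $f$ and $M$. By Hahn--Banach, the last line can be solved exactly when $\|[Dw]_N\|_{r_2}\ge1$ for every monic $D$ of degree $Mk$.

We claim that each counterexample gives a point of $\mathcal Z_\zeta$ for at least half of all $\zeta$. Take $G$ from Lemma~\ref{lem:pade}(i). The bivector $\Xi$ of $\xi$ is bounded on $S_{r_{11}}$ by the maximum principle. By averaging, $|\xi|\le k^2/2$ at all samples for at least half of all $\zeta$.

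Apply Lemma~\ref{lem:cartan}(iii) to $h$, with radii $r_9<r_{10}$, to obtain a polynomial $D_0$. Replace $G$ and $\Xi$ by their remainders modulo $z^{CN}D_0^{q_1+1}$. By Hermite's formula on $|z|=r_{11}$, they change by $O(e^{-2k^2}|z|^N|h|^{q_1+1})$ on $S_{r_9}$. The new $G$ has no zeros there. The new quotient $\mathbf P/(z^Nh^{q_1})$ is rational, and is $O(e^{-2k^2})$ on $S_{r_9}$.

Let $D_1$ be the factor of $(\Nm h)^{q_1}$ whose zeros have modulus at least $r_9$, and put $1+u=D_1[1/D_1]_{CN}$. Multiplication by $1+u$ clears the denominators of the quotient, and $u$ satisfies the required bound. The ideal of $G$ contains $\Nm h$ and has no zeros in $S_{r_9}$, so it contains $1+u$. Reducing coefficients modulo $\Nm h$ gives $b$. This proves the claim. By Fubini's theorem, $p(\mathcal Z_\zeta)$ has measure at least $1/2$ for some $\zeta$.

\smallskip\noindent\emph{Step 3: a contradiction.}
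Mark $p$, $Q$, $u$, and the normalized coefficients of $G,c,v$, and apply Lemma~\ref{lem:sard}. All singular values of the marked part of $T$ are at least $1$, and their product is at most $e^{Ck^2}$. Hence that part has norm at most $e^{Ck}$ on a real subspace of codimension at most $k/(2n)$. For each $i$, this subspace contains a unit vector whose only nonzero entry is a polynomial $\dot p_i$ of degree less than $k/(2n)$.

Let $\dot G_i$ be the corresponding variations. The linearized equations show that Step~1 applies to $(G,G\wedge\dot G_i)$, as it does to $(G,\Xi)$. We obtain a curve $\hat g$ on $S_{r_8}$ and holomorphic tangent fields $\xi_1,\dots,\xi_n,\xi$ along it. They are $O(e^{Ck})$ at the samples, because $Q$ is marked. Everywhere they are $O(e^{Ck}|G|^{-2})$. Moreover,
\[
 \|[\dot x(\xi_i)]_N\|_{r_2}\le e^{Ck},\qquad
 \dot x(\xi_i)\equiv z^k\dot p_iE_i\pmod{z^{2k}},\qquad [\dot x(\xi)]_N=w.
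\]
Put $\gamma_0=\Omega(\xi_1,\dots,\xi_n)$, and define $\gamma_i$ by substituting $\xi$ for $\xi_i$. These functions are holomorphic. Lemma~\ref{lem:cartan}(i) and subharmonicity give $|\gamma_i|\le e^{Ck^2}$ on $S_{r_7}$. At the samples, $|\gamma_i|\le e^{Ck}$. For large $C_2$, the Taylor coefficients of order at least $J$ contribute at most $1$ on $S_{r_6}$. Discrete Fourier inversion therefore gives $|\gamma_i|\le e^{Ck}$ on $S_{r_4}$.

Put $\pi=\prod\dot p_i$ and $\phi=\Omega(E_1,\dots,E_n)\not\equiv0$. Then
\[
 \gamma_0\equiv z^{nk}\phi\pi\pmod{z^{nk+k}},\qquad\deg\pi<k/2,\qquad \|\pi\|_{r_2}\ge e^{-Ck},
\]
the last bound by multiplicativity of Mahler measure. On the circle $|z|=r_2$, the polynomial $\pi$ is comparable to its maximum on an arc of length $c/k$. Hence $\|\phi\pi\|_{r_2}\ge k^{-C_f}\|\pi\|_{r_2}$, while its terms of order at least $k$ are exponentially smaller. Thus $\sup_{S_{r_3}}|\gamma_0|\ge e^{-Ck}$.

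Lemma~\ref{lem:cartan}(iii) gives a monic $D$ of degree at most $Ck$ with $|D/\gamma_0|\le e^{Ck}$ on $S_{r_3}$. Cramer's rule $\gamma_0\xi=\sum\gamma_i\xi_i$ now yields $\|[Dw]_N\|_{r_2}\le e^{Ck}$. None of these constants depends on $M$. For large $M$, the polynomial $z^{Mk-\deg D}D$ contradicts the last line of the model.
\end{proof}

\section{Two potentials on the smooth locus}\label{sec:pot}

Let $\omega$ be the singular Ricci-flat metric in the hyperplane class of $Y$. It is invariant and smooth on $Y_{\rm reg}$, and $\omega^n$ is a constant multiple of $\Omega\wedge\bar\Omega$. We use three known facts.
\begin{enumerate}[label=\textup{(\alph*)}]
\item On the cone, $\omega=i\ddb\ell$, where $\ell$ is plurisubharmonic and $\ell-\log|(x,\check x)|^2$ is bounded. More generally, the Monge--Amp\`ere equation $(\omega+i\ddb u)^n=e^F\omega^n$ has a bounded solution, smooth on $Y_{\rm reg}$, for every normalized smooth $F$~\cite{EGZ09}.
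\item One has $\omega\ge c\,\omega_Y$~\cite{CCH25}.
\item The restricted holonomy has no flat factor. It is a product of groups $\mathrm{SU}$ and $\mathrm{Sp}$ in their standard representations~\cite{GGK19}.
\end{enumerate}
Put $\varrho=\log(|x_0|^2+|x_1|^2)-\ell$. Then $i\ddb\varrho\ge-\omega$, and $\varrho\to-\infty$ at $Z$. By (b) and the volume equation, $\omega\le Ce^{-C\varrho}\omega_Y$ on $X^\circ$.

\subsection{A barrier at the boundary}
The first potential keeps the boundary of a curve away from $Z$ at almost no cost in the second variation. Choose invariant linear forms $l_2,\dots,l_n$ such that $[x_0:x_1:l_2:\dots:l_n]$ is finite on $Y$. Put $\mathsf r=(|x_0|^2+|x_1|^2)/\sum|l_j|^2$. Fix a smooth nonincreasing $\vartheta$, equal to $1$ on $[0,3]$ and to $0$ on $[4,\infty]$.

\begin{lemma}\label{lem:barrier}
For every $\epsilon>0$ there is a bounded smooth invariant function $\Phi_0\ge0$ on $X^\circ$ with the following property. For all small $r_*>0$ and all $\Lambda>0$, put $\Phi=\Phi_0+\Lambda\vartheta(\mathsf r/r_*)$. Then there is a smooth invariant Hermitian metric $\gamma$ on $X^\circ$ with
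\[
 \gamma^n=\omega^n,\qquad\tr_\gamma(\omega+i\ddb\Phi)\le n+\epsilon.
\]
On $\{\mathsf r\le2r_*\}$ it can be chosen independently of $\Lambda$.
\end{lemma}
\begin{proof}
Call a real $(1,1)$-form \emph{small} at a point if it is not positive definite, or if its determinant relative to $\omega$ is less than $(1+\epsilon/n)^n$. This is equivalent to the existence, at that point, of a $\gamma$ satisfying the strict trace inequality. The conditions on $\gamma^{-1}$ are convex if we allow $\gamma^n\le\omega^n$. A partition of unity followed by rescaling therefore produces $\gamma$ for any form that is small everywhere.

The functions $\ell_1=\ell-\epsilon\varrho/(2n)$ and $\ell_2=\log\sum|l_j|^2+C$ have small Levi forms: the first form is at most $(1+\epsilon/2n)\omega$, and the second is degenerate. Choose $C$ so that $\ell_1<\ell_2$ on the boundary of a fixed neighborhood of $Z$, and so that $0$ is a regular value of $\ell_1-\ell_2$. Close to $Z$ we have $\ell_2<\ell_1$.

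Let $\ell+\Phi_0$ be a regularized minimum of $\ell_1,\ell_2$ in this neighborhood, and $\ell_1$ elsewhere. Its Levi form is a convex combination of the two, minus a positive multiple of $|\partial(\ell_1-\ell_2)|^2$. Where one weight is nearly $1$, it is small by openness. Elsewhere it has a negative direction once the regularization is narrow enough. Add a constant to make $\Phi_0\ge0$.

Near $Z$, the form $\omega+i\ddb\Phi$ is pulled back from $\PP^n$. There it is nonpositive on the vectors annihilated by $\partial\mathsf r$ and by all $dl_j$. Such vectors exist because $Z$ has codimension two. Hence the pullback is nowhere positive definite.
\end{proof}

\subsection{A potential that detects flat directions}
Fix $d\ge1$. Give $\mathbf X=(X^\circ)^d$ the product metric, with curvature tensor $R$. For a positive Hermitian endomorphism $H$, put
\[
 \hh(H)=\tr(H-I)-\log\det H\ge0.
\]
Then $\|H-I\|\le C(\sqrt\hh+\hh)$ and $\log\|H^{-1}\|\le1+\hh$. Fix a smooth function $\mathfrak b$ on $\R$ with $1/2\le\mathfrak b'\le1$ and $\mathfrak b''(x)\le-c/(1+x^2)$.

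\begin{lemma}\label{lem:curv}
There are a compact set $\mathbf K\subset\mathbf X$, a number $\epsilon_0>0$, and a smooth function $\Pi$ on $T\mathbf X$, invariant under $\Gamma^d$ and permutations, with the following properties.
\begin{enumerate}
\item One has $-C\log(2+|v|)\le\Pi(v)\le C$, and the fiber derivative of $\Pi$ is bounded.
\item Let tangent vectors $\tilde W_i$ of $T\mathbf X$ at $v$ project to $W_i$, and suppose that $H=\sum W_i\otimes W_i^*$ is positive. Then
\[
 \sum_i\Bigl(\ddb\Pi(\tilde W_i)+\frac{c\,|\partial\Pi(\tilde W_i)|^2}{\log^2(2+|v|)}\Bigr)
 \le\mathsf q(v)+C\bigl(\sqrt{\hh(H)}+\hh(H)\bigr).
\]
Here $\mathsf q(v)=-1/2$ if $v$ does not lie over $\mathbf K$, or if $|v|\ge1/\epsilon_0$ and $|R(v,\bar v)|\le\epsilon_0|v|^2$. Otherwise $\mathsf q(v)=C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Normalize the volume to $1$, write $\Box=\sum\nabla_i\nabla_{\bar i}$, and let $\varrho$ denote the sum over the factors. Then $\Box\varrho\ge-C$. Integration by parts gives $\int_{\{-2T<\varrho<-T\}}|\nabla\varrho|^2\le CT$, so $\mathbf X$ has cutoff functions of arbitrarily small energy. Hence bounded harmonic tensors are parallel.

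Also $\int\Box\varrho=0$. Indeed, on one factor $\omega+i\ddb\varrho$ is an average of divisors $D$ of the pencil. Each measure $[D]\wedge\omega^{n-1}$ has the mass of $\omega^n$. It does not charge the proper subvariety $\{x_0=x_1=0\}$ of $D$, because $\omega$ has bounded potentials.

\smallskip\noindent\emph{Step 1.}
Let $Q(v)$ be $|R(v,\bar v)|^2$ times a nonzero, nonnegative, compactly supported invariant function on $\mathbf X$. Regard $Q$ as a tensor, and let $Q_0$ be its projection to the parallel tensors. Thus $Q_0$ is the average of $Q$ over holonomy orbits. By (c) and real analyticity it is positive, and we may assume that $Q_0\ge8|v|^4$. By Hahn--Banach, $Q-Q_0$ lies in the $L^1$ closure of $\Box C_c^\infty$. Hence some compactly supported tensor $\Psi$ satisfies
\[
 \Box\Psi\le Q-8|v|^4+e|v|^4,\qquad 0\le e\le C,\qquad\textstyle\int e\le1.
\]
The function $\Pi_1=\Psi(v)/(1+|v|^2)^2$ is smooth on $\PP(T\mathbf X\oplus\C)$. Since the metric is Ricci-flat, the horizontal trace of its Levi form is $(\Box\Psi)(v)/(1+|v|^2)^2$.

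\smallskip\noindent\emph{Step 2.}
The Levi form of $\log(1+|v|^2)$ is the vertical Fubini--Study form plus a horizontal form of trace zero. Choose $C_3$ so large that $C_3$ times the vertical form absorbs the vertical and mixed terms of $\ddb\Pi_1$, at the cost of $1$ in the horizontal trace. Let $\Pi_2$ be a regularized maximum of
\[
 \log(1+|v|^2)+q'\varrho\qquad\text{and}\qquad\log(1+|v|_{\omega_Y}^2)-C_4.
\]
For large $q'$, it equals the second function outside a compact subset of $\mathbf X$. As $C_4$ grows, it equals the first over an arbitrarily large compact set. By (b), the Levi form of the second function is at least $-C\omega$.

Thus $\ddb(\Pi_1-C_3\Pi_2)$ is bounded above by the pullback of a bounded family of Hermitian forms, whose trace is at most
\[
 \frac{Q-8|v|^4}{(1+|v|^2)^2}+F.
\]
Here $F=e+1-C_3q'\Box\varrho$ on the large compact set, and $F=C$ outside it, with $C$ independent of $C_4$. For large $C_4$ we have $\int F\le3$.

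\smallskip\noindent\emph{Step 3.}
Choose a smooth invariant $F_1\ge F$ with $\int F_1<4$. We require it to be constant and at least $F+5$ outside a compact set $\mathbf K\supset\Supp Q$. For large $\lambda$, solve the equation in (a) on $Y^d$ with density proportional to $e^{F_1/\lambda}$. Applying $\hh\ge0$ in the new metric gives
\[
 -\lambda\sum\ddb u(W_i)\le\lambda\hh(H)-F_1+4.
\]
Average $\Pi_1-C_3\Pi_2-\lambda u$ over the finite symmetry group, and compose with $\mathfrak b$. The resulting function has the stated properties.
\end{proof}

\section{Extremal curves}\label{sec:ext}

Fix $p$ as in Proposition~\ref{prop:free}. By Lemma~\ref{lem:pade}, Proposition~\ref{prop:step} follows once we find an admissible curve on $S_{e^{\sigma/2}}$, of $\omega_Y$-area at most $k^2$, satisfying \eqref{hard} and \eqref{soft}.

Let $d$ be the degree of $S/\Gamma\to\C$, and put $\nu=(n+1)d$. Set
\[
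 k_1=M_1k,\qquad L=t^2k_1,\qquad\beta=\rho^2L^2.
\]
The integer $M_1$ is fixed in Lemma~\ref{lem:frame}. We choose $t$ large, then $\rho$ large, and then $\sigma$ small, all independently of $f$ and $k$. Constants never depend on $\rho$. Take $\Phi_0$ from Lemma~\ref{lem:barrier} with $\epsilon=t^{-2}$.

\subsection{The functional}
Let $\cA$ be the Banach algebra of holomorphic functions on $S_{e^s}$ with $W^{1,2}$ boundary values. A \emph{competitor} is a number $s\in[-2\sigma,\sigma]$ and an admissible map $g$ on $S_{e^s}$ that satisfies \eqref{hard}, has a zero-free equivariant lift of class $\cA$, and sends the boundary into $X^\circ$.

In this section $G$ denotes $z^{m_0}$ times such a lift. The integer $m_0$ depends only on $f$ and is chosen so that $G$ is holomorphic as a map to $\hat Y$. Then $\ell(G)$ is subharmonic.

Write $z=e^{s-y+i\theta}$ and $G'=z\partial_zG$. Away from the critical values we regard $g$, locally, as a map to $\mathbf X$. All integrals over $(y,\theta)$ include the sum over the $d$ sheets. Put
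\begin{gather*}
 \langle u\rangle=L\int_{y<1/L}u\,dy\,d\theta,\qquad
 w_1(x)=1-(1-x)_+^2,\qquad\kappa(x)=x(1-x)_+^2,\\
 w=w_1(Ly)+k^{-12}w_1(y/y_0),\qquad y_0=\log(1/r_1).
\end{gather*}
For a kernel $\cK$ vanishing at $y=0$, define
\[
 T_0(\cK)=\int\cK\,\Delta\ell(G)+\int_{y=0}\partial_y\cK\,\Phi_0(g).
\]
Let $\mathsf E>0$ be the fundamental solution of $(1-L^{-2}\partial_\theta^2)^2$ on the circle. Put
\[
 \cK_{\theta_0}=L^{-1}\kappa(Ly)\mathsf E(\theta-\theta_0),\qquad\tau_0(\theta_0)=T_0(\cK_{\theta_0}).
\]
Thus $\tau_0$ measures the area in a boundary cell of size $1/L$. Since $|\mathsf E'|\le CL\mathsf E$, its values on neighboring cells are comparable.

Put $\mathfrak c(x)=\int_0^xdu/\log(e+u)$ and $\varrho_1=\ell-\log|x|^2\ge-C$. Fix a cutoff $\chi_0(Ly)\ge0$, not identically zero and supported in $1/4\le Ly\le3/4$. With a small constant $c_0$, define
\begin{multline*}
 \cF_0=T_0(w)+t^{-2}L\int\mathfrak c(\tau_0)\,d\theta+t^{-1}L\langle\chi_0\Pi(g'/L)\rangle\\
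 +c_0k^{-12}\int_\cS\mathfrak b(\varrho_1(g))+k^6\|[x_g-x_f]_N\|_{r_2}^2-\beta s.
\end{multline*}
The concave functions $\mathfrak b$ and $\mathfrak c$ let the second variation control first derivatives.

The competitor $(-\sigma,f_p)$ gives $\inf\cF_0\le\beta\sigma+C_tL$. By Lemma~\ref{lem:curv}(i), the third term is at least $-\frac12T_0(w)-C_tL$. Choose $\sigma$ so that $\beta\sigma/k^2$ is sufficiently small. Then every competitor within $1$ of the infimum has $s>-3\sigma/2$, satisfies \eqref{soft}, and has $\omega_Y$-area at most $k^2$ on $\{y>1/L\}$. It therefore suffices to find such a competitor with $s=\sigma$.

These competitors also satisfy
\begin{equation}\label{struwe}
 \int\tau_0\,d\theta\le C_t\rho^2.
\end{equation}
To see this, replace $s$ by $s-1/L$ and restrict $g$. The term $T_0(w)$ decreases by at least
\[
 L\int\tau_0\,d\theta+\int_{y>1/L}\kappa(Ly-1)\,\Delta\ell(G)-C_tL.
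\]
The second summand pays for the new $\mathfrak c$-term. The $\Pi$-term increases by at most $C_tL\int\log(2+\tau_0)$, and $-\beta s$ increases by $\rho^2L$. This proves \eqref{struwe}.

\subsection{A regular minimizer}
The infimum of $\cF_0$ need not be attained. We perturb the functional by making, for fixed $k$, the following choices in order:
\[
 g_0,\quad r_*,\quad\Lambda,\quad\Lambda_1,\quad\delta,\quad\delta_1,\quad\delta_2.
\]
Here $g_0$ is a competitor as close to the infimum as we wish. The number $r_*$ is so small that $\mathsf r>4r_*$ on the boundary of $g_0$. The numbers $\Lambda,\Lambda_1$ are large and $\delta,\delta_1,\delta_2$ are small. We write $o(1)$ for quantities that these choices make arbitrarily small for fixed $k$.

Take $\Phi$ and $\gamma$ from Lemma~\ref{lem:barrier}. On the cone put
\[
 \chi(x)=x+\Lambda_1^5e^{x/\Lambda_1^6},\qquad\hat\omega=i\ddb\chi(\ell),\qquad
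 \hat\gamma=\gamma+\Lambda_1^{-7}i\partial(\ell+\Phi)\wedge\bar\partial(\ell+\Phi).
\]
Then $\hat\omega^{n+1}\ge e^{\ell/\Lambda_1^6}\hat\gamma^{n+1}$. The form $\hat\gamma^{n+1}$ is a constant multiple of $\hat\Omega\wedge\overline{\hat\Omega}$, where $\hat\Omega=\Omega\wedge dx_0/x_0$.

We confine boundary values to the relatively compact region
\[
 \mathcal U=\{\mathsf r>r_*,\ |\ell+\Phi|<\Lambda_1^5\}.
\]
Let $\varpi_1\ge0$ be a smooth function of $\mathsf r$, supported in $\{\mathsf r\le2r_*\}$ and equal to $1/(\mathsf r-r_*)$ near $r_*$. Let $\varpi_2\ge0$ be the analogous function of $\ell+\Phi$, supported within distance $1$ of $\pm\Lambda_1^5$. Put
\[
 \Upsilon=\varpi_1^4+\varpi_2^4,\qquad
 \hat\Phi=\chi(\ell+\Phi)-\chi(\ell)+\Lambda_1^{-8}(\ell+\Phi)^2+\Upsilon\ \ge\ \Phi.
\]
On $\mathcal U$ we have
\begin{equation}\label{trace}
 \tr_{\hat\gamma}\bigl(\hat\omega+i\ddb(\hat\Phi-\Upsilon)\bigr)\le n+1+2t^{-2}.
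\end{equation}
Define $T$, $\tau$, and $\cF$ as before, with $\chi(\ell)$ and $\hat\Phi$ in place of $\ell$ and $\Phi_0$, and add $\delta\|G'\|_\partial^2$ to $\cF$. Here $\|\cdot\|_\partial$ is the Euclidean $L^2$ norm on the boundary. Then $\cF\ge\cF_0$, and $\cF(g_0)=\cF_0(g_0)+o(1)$.

On a sublevel set of $\cF$ the maps $G$ are bounded in $\cA$. Their boundary values stay in a compact subset of $\mathcal U$, because $|d\varpi_j|\le C(1+\varpi_j)^2$ and $\int\Upsilon$ is bounded. A minimizing sequence thus has a uniform limit $(s_*,G_*)$, which may meet $Z$ in the interior. We repel from $Z$ by a resultant.

After a linear change of $x_0,x_1$, choose $r<e^{s_*}$ such that $G_{*,0}$ has no zeros on $|z|=r$, and $G_{*,0},G_{*,1}$ have no common zeros on $|z|\ge r$. Let $\tilde G_0$ be $G_0$ divided by a fixed function carrying the zeros that \eqref{hard} and $z^{m_0}$ force on $z^{-1}(0)$. Near $G_*$ put
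\[
 \Res(G)=\prod_{z(\zeta)=0}\tilde G_0(\zeta)\prod_{\tilde G_0(\zeta)=0,\ |z(\zeta)|<r}G_1(\zeta).
\]
This function is holomorphic and bounded, and is nonzero exactly on competitors. Add to $\cF$ the terms
\[
 \delta_1\bigl(|s-s_*|^2+\|G-G_*\|^2_{L^2(S_r)}\bigr)+\delta_2\log(C_*-\log|\Res G|),
\]
with $C_*$ large. For $\delta_2\ll\delta_1$, the new functional attains a local minimum at a competitor $(s,G)$ near $(s_*,G_*)$, within $o(1)$ of $\inf\cF$. We fix it and suppose, for a contradiction, that $s<\sigma$.

Comparison with $\cF_0$ gives
\begin{equation}\label{excess}
 \int\tau\,d\theta\le C_t\rho^2,\qquad\int w\,\chi''(\ell)|\nabla\ell(G)|^2=o(1).
\end{equation}
The mean of $|\ell(G)|/\Lambda_1^6$ on each circle $y<y_0$ is $o(1)$. Finally, with $\Lambda_1$ fixed,
\begin{equation}\label{regul}
 \delta\|G'\|_\partial^2\longrightarrow0\qquad(\delta\to0),
\end{equation}
because $\inf\cF$ tends to its value at $\delta=0$.

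\subsection{Frames and variations}
Let $\mathcal T$ be the module of equivariant fields of class $\cA$ tangent to $\hat X$ along $G/z^{m_0}$. It is projective over the algebra $\cA$ of the disc, hence free of rank $\nu$. For $W_1,\dots,W_\nu\in\mathcal T$, let $H=\sum W_i\otimes W_i^*$ with respect to $\hat\omega$, and write $\hh=\hh(H)$.

\begin{lemma}\label{lem:frame}
There are a Blaschke product $B$ of degree $k_1$, divisible by $z^{3k}$ and with zeros in $|z|\le r_3$, and a basis $W_1,\dots,W_\nu$ of $B\mathcal T$, with the following properties.
\begin{enumerate}
\item On the boundary, $\sum_i(\hat\omega+i\ddb\hat\Phi)(W_i)\le\nu+Ct^{-2}+o(1)$, the error being in $L^1$.
\item On $y<1/L$, one has $\log\det H\ge-Ck_1y-o(1)$, the error being in $L^1$.
\item One has $\delta\|W_i'\|_\partial^2\to0$ as $\delta\to0$. The norms $\|W_i\|_\cA$ are bounded independently of $\delta_1,\delta_2$.
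\item One has $\|[\dot x(W_i)]_N\|^2_{r_2}\le e^{-2k}\int_\cS|W_i|_{\omega_X}^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Unitary frames.} A positive matrix function of class $W^{1,2}$ on the circle factors as $Q^*Q$ with $Q^{\pm1}$ of class $\cA$~\cite{CG81}. Using $\mathsf V$, regard $\mathcal T$ as a module of vector functions on the disc. It has a basis $\Xi$ that is unitary on the boundary for the Euclidean metric. It also has a basis $\xi=\Xi Q^{-1}$ that is unitary for $\hat\gamma$.

Evaluate the product of $\hat\Omega$ over the sheets on either basis. A fixed power of the result is a single-valued meromorphic function. Its zeros and poles lie at $0$ and at the critical values, and are determined by $f$. For $\xi$ it has constant modulus on the boundary. Hence the logarithm of $\det(\xi_i,\xi_j)_{\hat\gamma}$ is at least $-C_fy$.

We claim that $\|\xi'\|_\partial\le C(1+\|G'\|_\partial)$, where $C$ may depend on everything chosen before $\delta$. For $\Xi$, the boundary modulus of the above determinant is a smooth positive function of $z$ and $G$. The $L^2$ bound for the conjugate function then gives the claim for $\Lambda^\nu\Xi$. Since $\Xi$ is contractive in the disc, $\Xi^*\Xi'$ is positive semidefinite on the boundary, so it is bounded by its trace. The normal part of $\Xi'$ is $O(1+|G'|)$. This gives the claim for $\Xi$. Finally, the skew-Hermitian part of $Q'Q^{-1}$ is determined by the angular derivative of $Q^*Q$. It controls $Q'Q^{-1}$ in $L^2$, since that function is holomorphic and vanishes at $0$. The claim follows.

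\emph{Damping.} Take functions $\tilde\varpi_j$ of the same type as $\varpi_j$, with slightly larger support, that are at least $1+\varpi_j$ on $\Supp\varpi_j$. For suitable constants, the function
\[
 \mathsf p=C(r_*)\tilde\varpi_1+C(\Lambda)\Lambda_1^{7/8}\tilde\varpi_2
\]
satisfies $\tr_{\hat\gamma}i\ddb\Upsilon\le(1+\mathsf p)^8$. On the two supports, $\hat\Phi$ is at least $\Lambda$ and $\Lambda_1^2/2$, respectively. Since $\int\hat\Phi$ is bounded in terms of $k$, H\"older's inequality gives $\int\mathsf p(G)\,d\theta=o(1)$.

Sum $\mathsf p(G)$ over the sheets. By \eqref{regul}, we can choose $\lambda$ with $\sqrt\delta\ll\lambda\ll(1+\|G'\|_\partial)^{-1}$. Put
\[
 \mathsf o=1+\frac{e^{-|\theta|/\lambda}}{2\lambda}*\bigl(\mathsf p+\lambda|\partial_\theta\mathsf p|\bigr).
\]
Then $\mathsf o\ge1+\mathsf p$, $|\partial_\theta\mathsf o|\le\mathsf o/\lambda$, and $\int(\mathsf o-1)=o(1)$. Let $O$ be the outer function of modulus $\mathsf o^{-4}$. The fields $O\xi_i$ satisfy (i) by \eqref{trace}, since $\Upsilon$ vanishes off a set of measure $o(1)$. They also satisfy (iii).

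\emph{The multiplier.} Apply Proposition~\ref{prop:free} to each $O\xi_i$, after normalization, and multiply the resulting polynomials. Remove the factors with zeros in $|z|>r_3$; this costs a factor $C^k$ in the norm at radius $r_2$. Let $B_1$ be the Blaschke product with the remaining zeros. Then
\[
 \|[\dot x(B_1O\xi_i)]_N\|^2_{r_2}\le C^k\int_\cS|B_1O\xi_i|^2_{\omega_X}.
\]
Each additional factor $z$ improves this inequality by $(r_2/r_4)^2$. Put $B=(z/e^s)^{k_1-\deg B_1}B_1$ and $W_i=BO\xi_i$. For large $M_1$ we obtain (iv). The estimate $|B|\ge e^{-Ck_1y}$ gives (ii).
\end{proof}

\begin{lemma}\label{lem:var}
Every $W\in z^{3k}\mathcal T$ is the derivative of a holomorphic family of competitors with $s$ fixed. Suppose next that $U_0$ is an equivariant holomorphic tangent field divisible by $z^{3k}$, and that $U=G'+U_0$ is of class $\cA$ near the boundary. Then there are competitors $(s+\lambda,G_\lambda)$, for small $\lambda\ge0$, with $G_0=G$. Their derivative is $U_0$ at fixed points of $S$, and is $U$ in the coordinates $(y,\theta)$.
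\end{lemma}
\begin{proof}
Divide by $z^{m_0}$, and choose an equivariant regular $\tilde a$ with $\tilde a\cdot G\ne0$ on the closed domain. The first family is $\cR(\tilde a,G+\lambda W)$. For the second, put $D_\lambda\sum u_jz^j=\sum u_je^{-j\lambda}z^j$ and take
\[
 \cR\bigl(\tilde a,\ [G]_{2k}+D_\lambda(G-[G]_{2k}+\lambda W)\bigr).
\]
Near the boundary this is smooth in $\lambda$, with values in $\cA$, in the coordinates $(y,\theta)$. For $W=0$, its derivative at fixed points differs from $U_0$ by an element of $z^{2k}\mathcal T$, and we choose $W$ to cancel it. Both families preserve the $2k$-jet and the avoidance of $Z$.
\end{proof}

\subsection{The second variation}
Write $\partial T(\cK)(W)$ for the complex linear part of the first variation, and $\zeta=\log z$. Green's formula gives
\begin{align}
 \partial T(\cK)(W)&=\int_{y=0}\partial_y\cK\;\partial\hat\Phi(W)-4\int\partial_\zeta\cK\;(W,G')_{\hat\omega},\label{first}\\
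 \ddb T(\cK)(W)&=\int_{y=0}\partial_y\cK\;(\hat\omega+i\ddb\hat\Phi)(W)+\int\Delta\cK\;|W|_{\hat\omega}^2.\label{second}
\end{align}
We test with $\varphi W_i$, where $\varphi=1$ or
\[
 \varphi=\varphi_{\theta_0}=\bigl(1+k_1(1-e^{-i\theta_0-s}z)\bigr)^{-2}.
\]
On $y<1/L$, one has $|\varphi_{\theta_0}|\asymp(1+k_1|\theta-\theta_0|)^{-2}$. Write $\|\varphi\|$ for the boundary $L^2$ norm. In the next lemma $C$ is independent of $t$.

\begin{lemma}\label{lem:levi}
For these $\varphi$, and for $t$ large,
\begin{equation}\label{levi}
 \langle|\varphi|^2\hh\rangle\le Ct^{-1}\|\varphi\|^2,\qquad
 \langle\chi_0|\varphi|^2\mathsf q(g'/L)\rangle\ge-Ct^{-1}\|\varphi\|^2,
\end{equation}
and
\begin{equation}\label{gain}
 \int|\mathfrak c''(\tau)|\,|\partial\tau(\varphi W_i)|^2d\theta
 +\Bigl\langle\frac{\chi_0|\partial\Pi(\varphi W_i)|^2}{\log^2(2+|g'|/L)}\Bigr\rangle\le C_t\|\varphi\|^2.
\end{equation}
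Moreover, $\|[\dot x(W_i)]_N\|_{r_2}\le e^{-k/2}$ and
\begin{equation}\label{bulk}
 \int_{y<y_0}\tr H+\int_\cS\frac{|\partial\varrho_1(W_i)|^2}{1+\varrho_1^2}\le C_tk^{13}.
\end{equation}
\end{lemma}
\begin{proof}
At the minimizer, the sum of the Levi forms in the directions $\varphi W_i$ is nonnegative. We estimate each term, divided by $L$.

By \eqref{second} and Lemma~\ref{lem:frame}(i), the weight $w_1(Ly)$ contributes at most
\[
 2(\nu+Ct^{-2})\|\varphi\|^2-2\langle|\varphi|^2\tr H\rangle.
\]
Substitute $\tr H=\nu+\hh+\log\det H$. By Lemma~\ref{lem:frame}(ii) and $k_1/L=t^{-2}$, this is at most $Ct^{-2}\|\varphi\|^2-2\langle|\varphi|^2\hh\rangle$.

Since $|\Delta\cK_{\theta_0}|\le CL\mathsf E$, the $\mathfrak c$-term contributes at most
\[
 Ct^{-2}\bigl(\|\varphi\|^2+\langle|\varphi|^2\hh\rangle\bigr)-t^{-2}\int|\mathfrak c''(\tau)|\sum_i|\partial\tau(\varphi W_i)|^2.
\]
For the $\Pi$-term we use Lemma~\ref{lem:curv}(ii). Projection to $\mathbf X$ compresses $H$ and rescales it by $1+o(1)$, so the projected frame has defect at most $2\hh+o(1)$. We also use $Ct^{-1}(\sqrt\hh+\hh)\le\hh/2+Ct^{-2}$. Thus this term contributes at most
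\[
 t^{-1}\langle\chi_0|\varphi|^2\mathsf q\rangle+\tfrac12\langle|\varphi|^2\hh\rangle+Ct^{-2}\|\varphi\|^2,
\]
minus $c/t$ times the second quantity in \eqref{gain}.

We have $i\ddb\varrho_1=\omega-\omega_X$. For small $c_0$, the interior parts of the two terms of weight $k^{-12}$ therefore contribute at most $-ck^{-12}L^{-1}$ times
\[
 \int_{y<y_0}|\varphi|^2\tr H+\sum_i\int_\cS|\varphi|^2\Bigl(|W_i|_{\omega_X}^2+\frac{|\partial\varrho_1(W_i)|^2}{1+\varrho_1^2}\Bigr).
\]
The terms with $\delta$ and $\delta_1$ contribute $o(1)$ by Lemma~\ref{lem:frame}(iii). The resultant term is plurisuperharmonic.

It remains to consider the jet term, which contributes $k^6L^{-1}\sum\|[\varphi\dot x(W_i)]_N\|^2_{r_2}$. For $\varphi=1$, Lemma~\ref{lem:frame}(iv) absorbs it into the last display. Since $\mathsf q\le C$, we obtain \eqref{bulk} and $\int_\cS|W_i|^2_{\omega_X}\le C_tk^{13}$. Hence the jet term is exponentially small for every $\varphi$, and \eqref{levi} and \eqref{gain} follow.
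\end{proof}

Write $G'=\sum\eta_iW_i$. The vector $\eta$ is meromorphic in the disc, with poles only at the zeros of $B$ and at the critical values. The next lemma is where the absence of a flat factor is used.

\begin{lemma}\label{lem:power}
For sufficiently large $t$ there is $\alpha\in(0,1/4)$ such that
\[
 |\eta|\le C_tL(1+\tau(\theta))^{1/2-\alpha}\qquad\text{on }y=1/(2L).
\]
\end{lemma}
\begin{proof}
We first prove a local assertion. There are $\epsilon_1,\epsilon_2>0$, independent of $t$, with the following property. Suppose that $g(\zeta)\in\mathbf K$ and $|\eta(\zeta)|\ge L/\epsilon_2$. On the disc of radius $\epsilon_1/|\eta(\zeta)|$ about $\zeta$, suppose that $|\eta-\eta(\zeta)|\le|\eta(\zeta)|/2$ and that
\[
 \hh^*=\hh+|\ell|/\Lambda_1^6+L^{-2}\chi''(\ell)|\nabla\ell|^2
\]
has mean at most $\epsilon_2$. Then $\mathsf q(g'(\zeta)/L)=-1/2$.

Indeed, rescale to the unit disc. The area is $O(\epsilon_1^2)$, since $|G'|^2\le|\eta|^2\tr H$. By (b) and the mean value inequality for maps of small area, the half-disc is mapped into a coordinate ball near $\mathbf K$. Consider a sequence with $\epsilon_2\to0$ and $\Lambda_1\to\infty$. Rescale the logarithmic fiber coordinate of the cone by $\Lambda_1^{-7/2}$. Then $\hat\omega$ converges to the product of $\omega$ with a flat metric. Along a subsequence, the maps converge and the $W_i$ converge to a holomorphic frame with $H=I$. A holomorphic unitary frame is parallel, so $R(g',\bar g')=0$ in the limit. The last term of $\hh^*$ shows that the limit is constant in the flat direction. Hence $|g'(\zeta)|/|\eta(\zeta)|\to1$, and the assertion follows.

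Fix $\theta_0$ and apply \eqref{levi} with $\varphi_{\theta_0}$. For large $t$, the set where $\mathsf q\ne-1/2$ carries a definite fraction of the measure $\chi_0|\varphi|^2$. By the maximal inequality and \eqref{excess}, the hypothesis on $\hh^*$ fails only on a fraction $O(1/t)$. Fix $t$ accordingly. We obtain a set $\mathcal E$ in a rectangle $|\theta-\theta_0|\le C/k_1$, $1/4\le Ly\le3/4$, occupying a definite fraction of it, on which one of the two hypotheses on $\eta$ fails.

On a slightly larger rectangle, $\log|\eta|^2\le\log|G'|^2+1+\hh$. Subharmonicity, \eqref{levi}, and the definition of $\tau$ give
\[
 |\eta|\le C_tL(1+\tau(\theta_0))^{1/2},\qquad|\eta'|\le C_tL^2(1+\tau(\theta_0))^{1/2}.
\]
Hence $|\eta|\le C_tL(1+\tau(\theta_0))^{1/4}$ on $\mathcal E$. The two-constants theorem for $\log|\eta|$ proves the lemma.
\end{proof}

\subsection{Increasing the radius}
From now on constants may depend on $t$. Write $\eta=\psi+\eta^1$, where $\psi$ is the sum of the principal parts and $\eta^1$ is holomorphic in the disc. Put
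\[
 U=\sum\psi_iW_i,\qquad U_0=U-G'=-\sum\eta_i^1W_i.
\]
Let $\psi^*$ be the Hardy--Littlewood maximal function of $\psi$ on the circle $y=2/L$. It bounds $\psi$ and its derivatives, scaled by $L$, on the adjacent cells in $y\le1/L$. It is comparable on neighboring cells if we use only arcs of length at least $1/L$, as we shall.

Let $B_0$ be the Blaschke product of the critical values. Then $BB_0\psi$ is holomorphic, and $|BB_0|\ge c$ on $y\le2/L$. Put $p_0=2/(1-2\alpha)$. The theorem of M.~Riesz on the circle $y=1/(2L)$, the maximal theorem, Lemma~\ref{lem:power}, and \eqref{excess} give
\begin{equation}\label{psi}
 \|\psi^*\|_{L^{p_0}}\le CL\rho^{1-2\alpha}.
\end{equation}
Since $\max\tau\le CL\int\tau$, we also have $\psi^*\le k^2$, and $|\eta^1|\le k^2$ on $y\ge1/L$. Put
\[
 I=\int\psi^*(1+\tau)^{1/2}\log(2+\tau)\,d\theta.
\]
H\"older's inequality gives $I\le CL\rho^{2-\alpha}$.

\begin{lemma}\label{lem:firstvar}
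Let $\cK=L^{-1}w_1(Ly)$, or $\cK=L^{-1}\kappa(Ly)\mathsf g(\theta)$ with $|\partial_\theta^j\mathsf g|\le CL^j$ for $j\le4$. Then $|\partial T(\cK)(U)|\le CI$.
\end{lemma}
\begin{proof}
Take a partition of unity $\{\vartheta_j\}$ subordinate to arcs $I_j$ of length $O(1/L)$ with centers $\theta_j$. Fix $i$, and put $\mathsf f_j=\vartheta_j\psi_i\partial_y\cK/\varphi_{\theta_j}$ on $y=0$. Then
\[
 L^{-1}\kappa(Ly)\mathsf f_j=\int\tilde{\mathsf f}_j(\theta_0)\cK_{\theta_0}\,d\theta_0,\qquad
 \tilde{\mathsf f}_j=(1-L^{-2}\partial_\theta^2)^2\mathsf f_j.
\]
The function $\tilde{\mathsf f}_j$ is supported in $I_j$ and is $O(\psi^*(\theta_j))$. By \eqref{gain} and Cauchy--Schwarz,
\[
 \bigl|\partial T(L^{-1}\kappa\mathsf f_j)(\varphi_{\theta_j}W_i)\bigr|
 \le CL^{-1}\bigl(\psi^*(1+\tau)^{1/2}\log(2+\tau)\bigr)(\theta_j).
\]
Subtract the sum of these terms from $\partial T(\cK)(\psi_iW_i)$, using \eqref{first}. The boundary integrals cancel exactly. What remains is at most
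\[
 C\int_{y<1/L}Ly(1-Ly)\,\psi^*|W_i|\,|G'|.
\]
On each cell, $\int|W_i|^2\le CL^{-2}$ by \eqref{levi}, and $\int\kappa(Ly)|G'|^2\le C\tau$. Cauchy--Schwarz on each cell finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Use the second family of Lemma~\ref{lem:var}. Since $s<\sigma$ and $(s,G)$ is a local minimizer, the derivatives of the terms other than $-\beta s$ add up to at least $\beta$. We bound them in turn.

The weight $w_1(Ly)$ and the $\mathfrak c$-term contribute at most $CLI$, by Lemma~\ref{lem:firstvar}. For the latter, take $\mathsf g=\mathsf E*\mathfrak c'(\tau)$.

On the cell $I_j$, Lemma~\ref{lem:curv}(i) gives
\[
 |\partial\Pi(\psi_iW_i)|\le C\psi^*\bigl(|\partial\Pi(\varphi_{\theta_j}W_i)|+|W_i|\bigr).
\]
The mean of $\log^2(2+|g'|/L)$ over the part of the cell in $\Supp\chi_0$ is at most $C\log^2(2+\tau)$. By \eqref{gain}, the $\Pi$-term contributes at most $CLI$.

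From the weight $k^{-12}w_1(y/y_0)$, subtract the multiple of $\kappa(Ly)$ that has the same slope at $y=0$. Lemma~\ref{lem:firstvar} handles that multiple. By \eqref{first}, the remainder contributes at most
\[
 Ck^{-12}\int_{y<y_0}\min(Ly,1)|U|\,|G'|=O(1).
\]
Here we used $\int\min(Ly,1)|G'|^2\le Ck^2$, the bound \eqref{bulk}, and $|U|\le|G'|+Ck^2\sqrt{\tr H}$.

The $\varrho_1$-term varies by $U_0$. By \eqref{bulk} and the $L^2$ bound in Lemma~\ref{lem:pade}(i), it contributes $O(k^{-12+13/2+2+2})=O(1)$. The jet term is exponentially small by Lemma~\ref{lem:levi}. The $\delta$-term is at most $2\delta\|G'\|_\partial\|U'\|_\partial=o(1)$.

The $H^2$ norm of $\eta^1$ is bounded independently of $\delta_1,\delta_2$, so the $\delta_1$-term is $o(1)$. For the resultant, $\partial\Res(U_0)$ depends only on $\eta^1$ modulo the polynomial whose zeros are the values of $z$ at the zeros of $\tilde G_0$ in $S_r$. We may thus replace $\eta^1$ by a polynomial whose degree and size are bounded independently of $\delta_2$. Apply the Levi inequality to the resulting element $W$ of $B\mathcal T$. As in Lemma~\ref{lem:levi}, all terms are bounded above independently of $\delta_2$. Hence
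\[
 \delta_2\bigl|\partial\log(C_*-\log|\Res|)(W)\bigr|^2=O(1),
\]
and the resultant term contributes $O(\sqrt{\delta_2})$.

Altogether,
\[
 \rho^2L^2=\beta\le CLI+O(1)\le C\rho^{2-\alpha}L^2.
\]
This is false for large $\rho$. Hence $s=\sigma$, and Lemma~\ref{lem:pade}(ii) completes the proof as $k\to\infty$.
\end{proof}

\section{Runge approximation and the Oka-1 property}\label{sec:global}

A \emph{collar pair} is a pair $K\subset K'$ of compact smoothly bounded domains in an open Riemann surface such that $K'\setminus\operatorname{Int}K$ is a union of annuli. We repeatedly use the following consequence of Rouch\'e's theorem. Suppose that a curve meets a subvariety in finitely many interior points. Then any nearby curve with high enough contact at those points meets the subvariety nowhere else.

\begin{lemma}\label{lem:collar}
Let $K\subset K'$ be a collar pair and $\tilde K'\to K'$ a Galois $\Gamma$-cover, branched at most over a finite set $\Sigma\subset\operatorname{Int}K$. Let $f$ be an equivariant holomorphic map from a neighborhood of the preimage $\tilde K$ of $K$ to $Y$, with values in $Y_{\rm reg}$ off $\Sigma$. Then $f$ can be approximated on $\tilde K$, with jet interpolation over $\Sigma$, by maps near $\tilde K'$ with the same properties.
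\end{lemma}
\begin{proof}
Passing to a component and its stabilizer, assume that $\tilde K'$ is connected. Choose the data of Section~\ref{sec:jets} with $x_0\circ f\not\equiv0$, and lift $f$ to $X$. Enlarge $K$ slightly, and add to $\Sigma$ the points mapped to $Z$.

Exhaust a slightly larger collar by the sublevel domains $K_\lambda$ of a harmonic function without critical points. Let $\lambda_*$ be the supremum of those $\lambda$ for which approximants avoiding $Z$ off $\Sigma$ exist near $\tilde K_\lambda$. Suppose that $K_{\lambda_*}$ is relatively compact in the larger collar.

A product of Ahlfors functions gives a proper map $z$ from the interior of $K_{\lambda_*}$ to the unit disc that vanishes on $\Sigma$. It extends across the boundary without critical points there. Attaching punctured discs to $\tilde K_{\lambda_*}$ gives an affine curve $S$ as in Section~\ref{sec:jets}, with $S_1=\operatorname{Int}\tilde K_{\lambda_*}$. Choose $r_0$ with $\tilde K\subset S_{r_0}$, and take $\sigma$ from Proposition~\ref{prop:step}. Approximants exist near $\overline S_{e^{-\sigma}}$, hence on $S_{e^{\sigma/2}}$. Since $\sigma$ does not depend on the approximant, this contradicts the definition of $\lambda_*$.
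\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orb}]
\emph{Step 1: reduction to collars.}
Exhaust $M$ by smoothly bounded Runge domains, starting with a small neighborhood of $K$. At a change of topology, attach an arc or a disc and map it into $V\setminus(Z_V\cup\Supp\Delta)$. Then apply Mergelyan's theorem with interpolation~\cite[Theorem~2.13]{AF25} on a resolution. At each stage we retain high jets at the finitely many points mapped to $Z_V\cup\Supp\Delta$. With rapidly decreasing errors, the limit has the required properties. It therefore suffices to treat a collar pair $K\subset K'$, with a finite set $\Sigma\subset\operatorname{Int}K$ containing these points and the interpolation points.

\smallskip\noindent\emph{Step 2: the Calabi--Yau case.}
Here $K_V+\Delta$ is torsion~\cite{Gon11}. Its index-one cover has canonical singularities and trivial canonical class, and it ramifies to order $m_i$ along $D_i$. Take a further quasi-\'etale cover of maximal irregularity that is Galois over $V$. By Kawamata's theorem~\cite{Kaw85}, its Albanese map becomes a product after base change by an isogeny, and hence by multiplication by an integer.

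We obtain a Galois cover $\mathbf A\times Y\to V$, with group $\Gamma$, where $\mathbf A$ is abelian and $Y$ is a point or is as in Section~\ref{sec:jets}. Since $Y$ has neither irregularity nor a positive-dimensional automorphism group, $\Gamma$ acts diagonally. Enlarge $Z_V$ to contain the image of $\mathbf A\times Y_{\rm sing}$. The cover is \'etale off $Z_V\cup\Supp\Delta$.

The map $f$ defines a $\Gamma$-cover of $K$, branched at most over $\Sigma$, with an equivariant map to $\mathbf A\times Y$. This cover extends unbranched over the collar. Approximate the $Y$-component by Lemma~\ref{lem:collar}. For the $\mathbf A$-component, approximate its differential by Runge's theorem, keeping its periods, its jets over $\Sigma$, and its integrals between the points over $\Sigma$. We may assume that $\Sigma$ meets each component. Averaging and integration then give an equivariant approximant.

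Off $\Sigma$, the preimage of $Z_V$ has codimension two in the manifold $\mathbf A\times Y_{\rm reg}$. A generic equivariant perturbation, vanishing to high order over $\Sigma$, therefore avoids it there. The resulting map descends to $K'$. Off $\Sigma$ it lifts locally to $\mathbf A\times Y_{\rm reg}$, so the pullback of $D_i$ is divisible by $m_i$.

\smallskip\noindent\emph{Step 3: the Fano case.}
Put $H=-(K_V+\Delta)$ and $\mathcal C=\operatorname{Spec}\bigoplus_jH^0(V,\lfloor jH\rfloor)$. The cone $\mathcal C$ is klt, and its canonical sheaf has a generator of weight one. Its projection to $V$ has multiplicity $m_i$ along $D_i$~\cite{Wat81,Kol04}.

Choose a large, sufficiently divisible $e$, and give the coordinates $u$ of $\C^{e-1}$ weight one. Let $\hat V_1\subset\mathcal C\times\C^{e-1}$ be a general hypersurface of weight $e$. By Bertini's theorem it is klt off the origin. Its residue form has weight zero, and $\C^*$ acts freely in codimension one. Hence its quotient $V_1$ is a projective klt variety with $K_{V_1}\sim0$.

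The map $f$ lifts to $\mathcal C$: use a meromorphic function with divisor $\lceil f^*H\rceil$. Near a general point of $\hat V_1$ over the vertex of $\mathcal C$, the hypersurface is a graph over $\mathcal C\times\C^{e-2}$. After shrinking the lift by the $\C^*$-action, we therefore obtain a lift $f_1$ to $V_1$.

Let $Z_1\subset V_1$ be the union of the singular locus, the set $\{u=0\}$, and the sets lying over the vertex and over $Z_V$. It has codimension at least two and contains no component of $f_1$. Apply Step~2 to $f_1$ and $Z_1$, with high contact at the points mapped to $Z_1$, and project to $V$. Off $Z_1$ the new curve lifts locally to $\mathcal C$ minus its vertex. This gives the required divisibility.
\end{proof}

\begin{proof}[Proofs of Theorems~\ref{thm:klt} and~\ref{thm:kappa}]
By~\cite[Proposition~2.7]{AF25}, a manifold is Oka-1 if Runge approximation with jet interpolation holds whenever a disc is attached to a compact bordered domain along an arc. For $V_{\rm reg}$ this follows from Theorem~\ref{thm:orb} with $\Delta=0$ and $Z_V=V_{\rm sing}$.

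Let $V'$ be a projective manifold birational to $V$. A small perturbation, preserving the prescribed jets, moves a given curve out of the locus where $V'\dashrightarrow V$ is not an isomorphism. Approximate its image in $V$, with high contact at the finitely many points where it meets that locus. The approximants lift to $V'$ by properness, and the lifts converge to the given curve.

Finally, a projective manifold of numerical Kodaira dimension zero is birational to a terminal variety with numerically trivial canonical class~\cite{Dru11,Gon11}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
Apply Theorem~\ref{thm:orb} inductively, with rapidly decreasing errors, to an increasing sequence of discs. At each stage add a small disjoint disc and map it constantly to the next point of a dense sequence in $V_{\rm reg}\setminus\Supp\Delta$. Retain that value, and high jets at all points already mapped to $\Supp\Delta$.
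\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fib}]
A projective manifold with nef anticanonical bundle is a holomorphic fiber bundle, with rationally connected fiber, over a manifold with numerically trivial canonical class~\cite{CH19}. The fiber is Oka~\cite{ADGWXa}, and the base is Oka-1 by Theorem~\ref{thm:kappa}. The total space of such a bundle is Oka-1~\cite{AF25}.

Now let $\pi:V'\to V$ be an abelian fibration, smooth over a Zariski open set $V^\circ\subset V_{\rm reg}$. Choose $Z_V$ of codimension two such that, near each point of $V\setminus Z_V$ on a discriminant divisor $D$, the map $\pi$ has a section after extracting an $m(D)$th root of the equation of $D$.

Let $K\subset K'$ be a collar pair and $f:K\to V'$ a generic curve. Approximate $\pi\circ f$ by $b:K'\to V$ as in Theorem~\ref{thm:orb}, with high contact at the points mapped outside $V^\circ$. By the implicit function theorem, $b|_K$ has a lift that is close to $f$ and has the prescribed jets. At the finitely many other points mapped outside $V^\circ$, the curve $b$ has local lifts. Since the fibers are connected, these lifts extend to a continuous lift on $K'$. Over $V^\circ$, the relative exponential map is a fiber-dominating spray. The Oka principle for sections of ramified maps~\cite{For03} gives a holomorphic lift with approximation and interpolation.
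\end{proof}

\section{Conjectures and further directions}\label{sec:end}

Theorem~\ref{thm:orb} treats a single orbifold. To pass through the tower associated with an arbitrary special manifold, one also needs good minimal models and a version for families.

\begin{conjecture}
Theorem~\ref{thm:orb} holds for sections of a projective family of Calabi--Yau or Fano orbifolds over an open Riemann surface, provided that the given section is defined near all degenerate fibers.
\end{conjecture}

The argument above handles families with finite monodromy, and Corollary~\ref{cor:fib} handles abelian fibers. In general, the Kodaira--Spencer class makes the coefficients $\eta$ of Section~\ref{sec:ext} nonholomorphic, and we have no substitute for Lemma~\ref{lem:power}. Nor does the proof give families of curves of uniform size, as the criterion of~\cite{ADGWXa} for the full Oka property requires.

\end{document}
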